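\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,dsfont,enumerate}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{op}{Open Problem}
\theoremstyle{definition}
\newtheorem{Def}[Th]{Definition}
\newtheorem{Rem}[Th]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\1}{\mathds 1}
\newcommand{\e}{\mathrm e}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\V}{\mathsf V}
\newcommand{\fn}{\mathfrak n}
\newcommand{\Drop}{\mathsf{Drop}}
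\newcommand{\Sm}{\mathsf{Small}}
\newcommand{\Hit}{\mathsf{Hit}}
\newcommand{\eps}{\varepsilon}

\title{Exact asymptotics and fluctuations of the Wulff droplet\\ in the planar Ising and Potts models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the two-dimensional Ising and Potts models, at any temperature below the critical one, in a box of side $N$ conditioned to contain a prescribed excess of one colour. We compute the probability of this event up to a factor $1+o(1)$, uniformly from the central limit regime to the regime of a macroscopic droplet fitting in the box. For the Ising model, the prefactor is the one predicted by the droplet theory of Langer and Voloshin. It follows that the condensation transition of Biskup, Chayes and Koteck\'y takes place in a window of width $N^{2/3}$, shifted by order $N^{2/3}\log N$, in which a droplet appears according to a logistic law. We then identify the law of the droplet. If its radius is of order $R$, its position is uniform, its shape has explicit Gaussian fluctuations of order $R^{1/2}$ around the Wulff crystal, and in windows of size $R^{2/3}\times R^{1/3}$ its boundary converges to a Brownian motion minus a parabola. In particular, the typical facet length and local roughness have limit laws at scales $R^{2/3}$ and $R^{1/3}$.
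\end{abstract}

\section{Introduction}

When a ferromagnet below its critical temperature is forced to contain many spins of the wrong sign, they gather in a droplet. For the planar Ising model, Dobrushin, Koteck\'y and Shlosman~\cite{DKS} proved at low temperature that this droplet has the shape predicted by Wulff, and Ioffe and Schonmann~\cite{IS} reached all subcritical temperatures. Biskup, Chayes and Koteck\'y~\cite{BCK} then found, to leading order, the smallest excess at which a droplet forms. These are first-order results. For a macroscopic droplet in a box of side $N$, they give the probability of the excess up to a factor $\exp(O(\sqrt N\log N))$, and they place the interface within distance $O(N^{3/4}\sqrt{\log N})$ of a Wulff shape whose location is not specified.

A much finer picture is expected: Gaussian fluctuations of order $N^{1/2}$ for the shape, and a convex hull made of facets of length $N^{2/3}$, from which the interface deviates by $N^{1/3}$. Parts of it have been proved in models where one constrains the area enclosed by a curve instead of the magnetisation. Dobrushin and Hryniv~\cite{DH1,DH2} obtained Gaussian fluctuations for open interfaces. Alexander~\cite{Ale01} and Hammond~\cite{Ham} studied the roughness of large circuits in the subcritical random-cluster model. D'Alimonte and Panis~\cite{DP} proved, for an oriented random walk, that the typical facet length and local roughness are exactly of order $N^{2/3}$ and $N^{1/3}$. They introduce their walk as a toy model for the Ising droplet, and end their article by raising the same question for the Potts droplet.

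In this paper we treat the spin models themselves, conditioned on the magnetisation, at every subcritical temperature. We obtain the exact asymptotics of the probability of the conditioning event, and the scaling limit of the droplet at the macroscopic, Gaussian and cube-root scales.

\subsection{Definition of the model and statement of the main results}

Fix an integer $q\ge2$ and $\beta>\beta_c=\log(1+\sqrt q)$. A \emph{site} is the centre of a unit square of $\Z^2$, and $\Lambda_N$ is the set of the $N^2$ sites in $[0,N]^2$. The Potts measure $\PP_N$ gives to $\sigma\in\{1,\dots,q\}^{\Lambda_N}$, extended by the colour $1$ outside $\Lambda_N$, a probability proportional to $\exp(-\beta\sum_{x\sim y}\1_{\sigma_x\ne\sigma_y})$. Let $\langle\cdot\rangle_c$ be the infinite-volume state with boundary colour $c$, and set
\[
m:=\langle\1_{\sigma_x=2}\rangle_2-\langle\1_{\sigma_x=2}\rangle_1>0,\qquad
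\eta_x:=\frac{\1_{\sigma_x=2}-\langle\1_{\sigma_x=2}\rangle_1}{m},\qquad
\V:=\sum_{x\in\Lambda_N}\big(\eta_x-\E_N[\eta_x]\big).
\]
Thus $\V$ is the excess of colour $2$, measured as a volume of the second phase. For $q=2$, $m$ is the spontaneous magnetisation and $2m\V$ is the centred total magnetisation. Throughout, $v$ is a possible value of $\V$, and $\PP_N^v:=\PP_N[\,\cdot\,|\,\V=v]$. We need the sums of truncated correlations
\[
\chi:=\sum_y\langle\eta_x;\eta_y\rangle_1,\qquad \chi':=\sum_y\langle\eta_x;\eta_y\rangle_2,\qquad \chi_3:=\sum_{y,z}\langle\eta_x;\eta_y;\eta_z\rangle_1 .
\]
Let $\tau$ be the surface tension, seen as a norm on $\R^2$ (see (F4) below), and $\tau_0:=\tau((1,0))$. The \emph{Wulff shape} is $W:=\{t\in\R^2: t\cdot x\le\tau(x)\text{ for all }x\}$, and $|W|$ is its area. Define
\begin{equation}\label{eq:n}
\fn(R):=\frac{\e^{-2|W|R}}{4\pi^{3/2}|W|^{1/2}R^{5/2}},\qquad R_c:=\Big(\frac{2\chi N^2}{|W|}\Big)^{1/3},\qquad v_c:=\frac32|W|R_c^2 .
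\end{equation}
The threshold $v_c\asymp N^{4/3}$ is that of~\cite{BCK}. For $v\ge0.9\,v_c$, let $R=R(N,v)$ be the larger of the two positive solutions of
\begin{equation}\label{eq:R}
|W|R^2+\chi N^2/R=v .
\end{equation}
The excess can be produced by bulk fluctuations or by a droplet. The two contributions are
\begin{align}
\mathsf G&:=\frac{1}{m\sqrt{2\pi\chi}\,N}\exp\Big(-\frac{v^2}{2\chi N^2}+\frac{\chi_3v^3}{6\chi^3N^4}\Big)&&\text{if }v\le2v_c,\\
\mathsf D&:=\frac{\kappa}{m}\,\frac{(N-2\tau_0R)^2\,\fn(R)}{\sqrt{1-\chi N^2/(2|W|R^3)}}\exp\Big(-\frac{\chi N^2}{2R^2}+\frac{\chi_3N^2}{6R^3}\Big)&&\text{if }v\ge0.9\,v_c,
\end{align}
each being set to $0$ outside the indicated range. The constant $\kappa$ is given by the theorem below.

\begin{Def}[The droplet]
Among the nearest-neighbour connected components of $\{\sigma=2\}$, seen as unions of unit squares, choose one of largest diameter. Its outer boundary is a circuit $\Gamma$ of $\Z^2$. We let $\Drop$ be the event that $\Gamma$ has diameter larger than $\log^2N$.
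\end{Def}

We fix $\alpha<|W|/(4\tau_0^2)$. This says that a Wulff shape of area $\alpha$ fits strictly inside the unit square.

\begin{Th}[Exact asymptotics]\label{th:1}
There exists $\kappa=\kappa(q,\beta)\in(0,\infty)$, with $\kappa=1$ when $q=2$, such that as $N\to\infty$, uniformly in $0\le v\le\alpha N^2$,
\[
\PP_N[\V=v]=(1+o(1))(\mathsf G+\mathsf D),\qquad \PP_N^v[\Drop]=\frac{\mathsf D}{\mathsf G+\mathsf D}+o(1).
\]
\end{Th}

For instance, if $v/N^2\to a\in(0,\alpha)$ and $R_0:=\sqrt{v/|W|}$, then
\[
\PP_N[\V=v]\sim\frac\kappa m\,\e^{\chi|W|/(2a)}\,(N-2\tau_0R_0)^2\,\fn(R_0)\asymp N^{-1/2}\e^{-2\sqrt{|W|v}} .
\]
At the other end of the range, we obtain the behaviour at the threshold, which was left open in~\cite{BCK}.

\begin{Cor}[The critical window]\label{cor:window}
Let $x\in\R$. If
\[
v=v_c+\frac{R_c}{2}\Big(x-\log\frac{\kappa N^2}{2\sqrt3\,\pi R_c}+\frac{13\chi_3|W|}{6\chi}+o(1)\Big),
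\]
then $\PP_N^v[\Drop]\to(1+\e^{-x})^{-1}$.
\end{Cor}

We turn to the geometry of $\Gamma$. Write $e_\vartheta=(\cos\vartheta,\sin\vartheta)$ and $\tau(\vartheta)=\tau(e_\vartheta)$.

\begin{Def}[Centre, facet length and local roughness]
Let $|W|R_\Gamma^2$ be the area enclosed by $\Gamma$. Its \emph{centre} $z_\Gamma$ is its Steiner point: the point for which $H(\vartheta):=\max_{x\in\Gamma}(x-z_\Gamma)\cdot e_\vartheta$ is orthogonal to $\cos$ and $\sin$. Fix $\vartheta_0$. Let $x_0\in\partial W$ have outer normal $e_{\vartheta_0}$, and let $\varrho:=(\tau+\tau'')(\vartheta_0)$ be the radius of curvature there. Let $P$ be the last point of $\Gamma$ on the ray $z_\Gamma+\R_+x_0$. We call $\mathsf{FL}$ the length of a side of the convex hull of $\Gamma$ met by this ray, and $\mathsf{LR}$ the distance from $P$ to the boundary of this hull.
\end{Def}

\begin{Th}[Scaling limits of the droplet]\label{th:2}
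Let $0\le v=v_N\le\alpha N^2$ satisfy $\liminf\PP_N^v[\Drop]>0$. Under $\PP_N^v[\,\cdot\,|\,\Drop]$, the sequence $(R_\Gamma^2-R^2)/N$ is tight, and the following convergences in law hold jointly, the limits in \textup{(i)}, \textup{(ii)} and \textup{(iii)} being independent.
\begin{enumerate}[\upshape(i)]
\item $(z_\Gamma-(\tau_0R,\tau_0R))/(N-2\tau_0R)$ converges to a uniform point of $[0,1]^2$.
\item $(H-R_\Gamma\tau)/\sqrt{R_\Gamma}$ converges, for the uniform topology, to the centred Gaussian process $\xi$ with covariance
\begin{equation}\label{eq:cov}
\frac{\tau(\vartheta)\tau(\vartheta')}{2|W|}-\frac1{2\pi}+\frac1\pi\sum_{k\ge2}\frac{\cos k(\vartheta-\vartheta')}{k^2-1}.
\end{equation}
The Hausdorff distance between $\Gamma$ and $z_\Gamma+R_\Gamma\partial W$, divided by $\sqrt{R_\Gamma}$, converges to $\max|\xi|$.
\item Let $B$ be a two-sided standard Brownian motion. The image of $\Gamma$ under
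\[
P+a\,e_{\vartheta_0+\pi/2}+a'e_{\vartheta_0}\longmapsto\big(\varrho^{-1/3}R_\Gamma^{-2/3}a,\ \varrho^{1/3}R_\Gamma^{-1/3}a'\big)
\]
converges, for the local Hausdorff (Fell) topology, to the graph of $B(t)-t^2/2$. If $\widehat B$ is the least concave majorant of this function, then $\varrho^{-1/3}R_\Gamma^{-2/3}\mathsf{FL}$ converges to the length of the maximal interval containing $0$ on which $\widehat B$ is affine, and $\varrho^{1/3}R_\Gamma^{-1/3}\mathsf{LR}$ converges to $\widehat B(0)$.
\end{enumerate}
\end{Th}

The last two limits are almost surely positive and finite. For $v\asymp N^2$, part (iii) therefore contains the analogue for the Ising and Potts droplets of the main theorem of~\cite{DP}. The vertices of $\widehat B$ were described in terms of Airy functions by Groeneboom~\cite{Gro89}.

\subsection{Related works and known results}

For the Ising model, the Gaussian local limit theorem for $v\le N^{4/3-\eps}$ is due to~\cite{DS,IS}. In~\cite{BCK}, $\log\PP_N[\V=v]$ is computed to leading order for $v\asymp N^{4/3}$, and droplets of intermediate size are excluded. The authors note that a second-order analysis would be needed at $v\sim v_c$. The finite-size corrections to this threshold have been investigated numerically, see e.g.~\cite{NH}. For Potts models, the possibility of a theory at the level of precision of~\cite{DKS} is pointed out in~\cite{CIV}.

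The quantity $\fn(R)$ will appear as the density, per site and per unit of enclosed area, of droplets of area $|W|R^2$. The exponent $5/4$ in the area comes from the droplet theory of Langer~\cite{Lan} and G\"unther, Nicole and Wallace~\cite{GNW}. The constant agrees with the universal formula of Voloshin~\cite{Vol}: formally integrating $\fn$ against $\e^{h\cdot\mathrm{area}}$ through the saddle point gives the imaginary part $\frac h{4\pi}\e^{-|W|/h}$. See~\cite{Rut} for a perturbative computation on the lattice. The closest rigorous result is that of Hryniv and Ioffe~\cite{HI}, who obtained sharp asymptotics for self-avoiding paths in a quadrant enclosing a given area.

Our main input is the Ornstein--Zernike theory of Campanino, Ioffe and Velenik~\cite{CIV}, recently revisited in~\cite{DM}. It has led to cube-root scaling limits for interfaces pushed against a flat wall~\cite{IOSV}.

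\subsection{A gluing strategy}

In the random-cluster representation, the droplet is bounded by a large dual cluster. We attach random discs to its vertices, in such a way that its probability factorises exactly at cone points, whatever their direction. Making an interaction positive in order to expand it goes back to~\cite{DKS}. An exact renewal structure in a fixed direction was built, by another method, by Ott and Velenik~\cite{OV}.

We then cut the cluster into four arcs and four short junctions. As in~\cite{DH1,HI}, the area acts on each arc as a slowly varying tilt. A global tilt is not available, since the droplet is a saddle point, so we let the tilt depend on the position of the junctions. All the microscopic constants cancel when the arcs are glued, which explains the form of~\eqref{eq:n}. Finally, the remaining clusters are handled by a local limit theorem, based on an induction in the style of Dobrushin~\cite{Dob}.

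\subsection{Open problems}

\begin{op}[Droplets pressed against the box]
Extend Theorem~\textup{\ref{th:1}} to $v/N^2>|W|/(4\tau_0^2)$.
\end{op}
\begin{op}[The constant $\kappa$]
For $q\ge3$, $\kappa$ involves the adsorption of a colour at an interface, see~\eqref{eq:kappa0} and~\eqref{eq:kappa}. Does it have a closed form?
\end{op}

\subsection{Organisation of the paper}

Section~\ref{sec:prelim} sets up the tools; three of its proofs are deferred to the appendix. Section~\ref{sec:bulk} deals with the bulk and Section~\ref{sec:loop} with a single large cluster. The main results are proved in Section~\ref{sec:main}.

\paragraph{Notations and conventions.} The positive constants $c,C$ may change from line to line. They depend only on $q,\beta,\alpha$ and on parameters already fixed. The closed Euclidean disc is written $B(x,r)$. A \emph{cone} is a closed convex cone with apex $0$ and opening in $(0,\pi)$, and $Y\Subset Y'$ means that $Y\setminus\{0\}$ lies in the interior of $Y'$.

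\section{Preliminary results}\label{sec:prelim}

\subsection{The random-cluster representation}

Set $\lambda:=q/(\e^\beta-1)<\sqrt q$. For a finite $D\subset\Z^2$, let $\phi_D$ give to a configuration $\omega$ on the graph induced by $D$ the probability $\lambda^{\#\text{open edges}}q^{\#\text{clusters}}/Z(D)$. For infinite $D$, take the increasing limit. Write $\phi:=\phi_{\Z^2}$ and $D_N:=\{0,\dots,N\}^2$. By planar duality and the Edwards--Sokal coupling~\cite{Gri}, $\PP_N$ is obtained as follows. Sample $\omega$ from $\phi_{D_N}$ and give an independent uniform colour to each bounded face of each cluster. A site takes the colour of the innermost such face containing it, and the colour $1$ if there is none.

For a finite connected subgraph $\cC$, we write $|\cC|$ for its number of vertices, $A(\cC)$ for the total area of its bounded faces, and $\phi_D[\cC]$ for the probability that it is a cluster. The cluster of $x$ is $\cC_x$. Given a cone $Y$, a vertex $z$ is a \emph{$Y$-point} of $\cC$ if $\cC\subset z+(Y\cup-Y)$. We use the following known facts.

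\begin{enumerate}[(F1)]
\item \cite{Gri} Given that $\cC$ is a cluster, the rest of $\omega$ has law $\phi_{D\setminus\cC}$. If $D'\subset D$, there is a coupling $\omega'\le\omega$ of $\phi_{D'}$ and $\phi_D$ in which $\omega'=\omega$ outside the clusters of $\omega$ meeting $D\setminus D'$. The measures increase with $\lambda$ and have the finite energy property.
\item \cite{BDC}, \cite[Section 5.6]{Gri} One has $\phi[|\cC_0|\ge n]\le C\e^{-cn}$.
\item \cite{Ale98} If the events $E,E'$ depend on edges in the vertex sets $U,U'$ and $\sum_{x\in U,y\in U'}\e^{-c|x-y|}$ is small enough, then $\phi[E\cap E']\le2\phi[E]\phi[E']$.
\item \cite[Theorem B, Sections 1.2 and 2.9]{CIV} The limit $\tau(x)=-\lim\frac1n\log\phi[0\leftrightarrow\lfloor nx\rfloor]$ is a norm and $\phi[0\leftrightarrow x]\le\e^{-\tau(x)}$. The curve $\partial W$ is analytic with positive curvature. There is $c_0\in(0,1)$ such that, with $Y_t:=\{y:t\cdot y\ge c_0\tau(y)\}$, for all $x\in\Z^2$ and $t\in\partial W$ with $t\cdot x=\tau(x)$,
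\[
\phi\big[x\in\cC_0,\ \cC_0\text{ has fewer than }c|x|\ Y_t\text{-points}\big]\le C\e^{-\tau(x)-c|x|}.
\]
\end{enumerate}

Revealing clusters one at a time and using (F1), we get, for $F_i\ge0$ with $F_2,\dots,F_k$ increasing,
\begin{equation}\label{eq:BK}
\phi_D\Big[\prod_{i\le k}F_i(\cC_{x_i});\ \cC_{x_1},\dots,\cC_{x_k}\text{ distinct}\Big]\le\phi_D[F_1(\cC_{x_1})]\prod_{i\ge2}\phi[F_i(\cC_{x_i})].
\end{equation}

\subsection{Decorated clusters and their renewal structure}

A \emph{decorated cluster} $\hat\cC$ is a finite connected subgraph $\cC$ with a radius $\rho_x\in\{0,1,\dots\}$ at each vertex. Its \emph{body} is the union of $\cC$ and of the discs $B(x,\rho_x)$.

\begin{Lemma}[Product form]\label{lem:product}
There are functions $a_k\ge0$ of finite vertex sets $S\ni0$, invariant under the lattice symmetries, such that $a_k(S)$ depends only on $S\cap B(0,k)$, $a_0$ is a positive constant, and
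\[
\phi[\cC]=q\sum_\rho w(\cC,\rho),\qquad\text{where}\quad w(\cC,\rho):=\lambda^{\#\textup{edges of }\cC}\prod_{x\in\cC}a_{\rho_x}(\cC-x).
\]
Under the law proportional to $w(\cC,\cdot)$, the radii are independent and $\rho_x\le k$ with probability at least $\exp(-C\e^{-ck})$. Moreover, $\phi_{D_N}[\cC]=(1+o(1))\phi[\cC]$ uniformly over $\cC\subset D_N$ at distance at least $\log^2N$ from the boundary of the box.
\end{Lemma}

\begin{proof}
Let $\psi_e(D):=\int_0^\lambda\phi_{D,l}[e\text{ open}]\dd l/l$, where $\phi_{D,l}$ has edge weight $l$. Then $\log Z(D)=|D|\log q+\sum_e\psi_e(D)$. Suppose that $D$ and $D'$ agree within distance $k$ of $e$. Comparing both with $D\cap D'$ through (F1) and (F2), the probabilities in the two integrals differ by at most $\min(l,C\e^{-ck})$. Hence
\begin{equation}\label{eq:psi}
|\psi_e(D)-\psi_e(D')|\le C\e^{-ck}.
\end{equation}
Since $\phi_D[\cC]=q\lambda^{\#\text{edges}}Z(D\setminus\cC)/Z(D)$, we have
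\[
\phi_D[\cC]=q^{1-|\cC|}\lambda^{\#\text{edges}}\exp\sum_e\big(\psi_e(D\setminus\cC)-\psi_e(D)\big).
\]
By~\eqref{eq:psi}, this extends to $D=\Z^2$ and gives the last assertion.

For a finite set $S$, share each term $\psi_e(\Z^2\setminus S)-\psi_e(\Z^2)$ equally between the points of $S$ closest to the midpoint of $e$. For $S\ni0$, let $g(S)$ be the total share of $0$, minus $\log q$. Then $\phi[\cC]=q\lambda^{\#\text{edges}}\prod_x\e^{g(\cC-x)}$, and $|g(S)-g(S\cap B(0,k))|\le C_1\e^{-c_1k}$ by~\eqref{eq:psi}. If $C_2$ is large, $g_k(S):=g(S\cap B(0,k))-C_2\e^{-c_1k}$ increases to $g(S)$. Take $a_0:=\e^{g_0}$ and $a_k:=\e^{g_k}-\e^{g_{k-1}}$. The probability that $\rho_x\le k$ is then $\e^{g_k-g}$.
\end{proof}

From now on, $\phi$ also samples these radii. A vertex $z$ is a $Y$-point of $\hat\cC$ if the body lies in $z+(Y\cup-Y)$. Call $z$ \emph{$\eta$-clear} if $\rho_x\le\eta|x-z|$ for all $x\in\cC$. If $Y\Subset Y'$ and $\eta$ is small, an $\eta$-clear $Y$-point of $\cC$ is a $Y'$-point of $\hat\cC$.

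\begin{Lemma}\label{lem:clear}
Fix a cone $Y$ and $\eta>0$. Given $\cC$ and $n$ of its vertices whose differences lie in $Y\cup-Y$, at least $cn$ of them are $\eta$-clear with probability at least $1-C\e^{-cn}$.
\end{Lemma}

A \emph{$Y$-piece} $\gamma$ is a decorated cluster, up to translation, having two vertices $x\ne x'$ such that its body lies in $(x+Y)\cap(x'-Y)$. We set $X(\gamma):=x'-x$ and $\bar w(\gamma):=w(\gamma)/a_0$. The piece is \emph{irreducible} if it has no $Y$-point other than $x$ and $x'$. Every piece is a concatenation of irreducible ones in a unique way. Moreover \emph{$\bar w$ is multiplicative under concatenation}, because a junction has radius $0$ and no disc of one piece meets another piece.

Let $n(t)$ be the outer normal at $t\in\partial W$. A cone $Y$ is \emph{admissible} for $t$ if its interior contains $n(t)$ and a unit lattice vector $e$ with $t\cdot e>0$. A $Y$-point $z\notin\{0,x\}$ \emph{separates} $0$ from $x$ if $z\in Y\cap(x-Y)$.

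\begin{Prop}[Renewal structure]\label{prop:renewal}
Let $Y$ be admissible for $t\in\partial W$. The following hold, with constants locally uniform in $t$.
\begin{enumerate}[\upshape(a)]
\item For all $x$, the probability that $x\in\cC_0$ and that $\hat\cC_0$ has fewer than $c|x|$ separating $Y$-points at distance at least $|x|/4$ from $\{0,x\}$ is at most $C\e^{-t\cdot x-c|x|}$.
\item $\mathsf p_t^Y(\gamma):=\bar w(\gamma)\e^{t\cdot X(\gamma)}$ is a probability measure on irreducible $Y$-pieces. Under it, $X$ has exponential tails and its mean $\mathsf p^Y_t[X]$ is a positive multiple of $n(t)$.
\item Let $Y\subset Y'$. In a two-sided chain of independent pieces of law $\mathsf p_t^{Y'}$ with a junction at $0$, let $\pi^+$ (resp.\ $\pi^-$) be the probability that the forward (resp.\ backward) half lies in $Y$ (resp.\ $-Y$). Then $\pi^\pm>0$ and $\pi^+\pi^-\,\mathsf p_t^Y[X]=\mathsf p_t^{Y'}[X]$.
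\end{enumerate}
\end{Prop}

\subsection{A rough bound on the shape of a large cluster}

An \emph{$(R,\eps)$-tube} with centre $z$ is the $\eps R$-neighbourhood of $z+R\,\partial W$. As $\tau$ is invariant under rotation by $\pi/2$, the length of $\partial W$ for the norm $\tau$ is $2|W|$.

\begin{Lemma}\label{lem:tube}
Let $E_R:=\{A(\cC_0)\ge|W|R^2-R^{3/2}\}$. Then $\phi[E_R]\le\e^{-2|W|R+o(R)}$. For each $\eps>0$, the probability that $E_R$ occurs and $\cC_0$ lies in no $(R,\eps)$-tube is at most $C\e^{-(2|W|+c)R}$.
\end{Lemma}

Lemmas~\ref{lem:clear} and~\ref{lem:tube} and Proposition~\ref{prop:renewal} are proved in the appendix.

\section{Analysis of the bulk}\label{sec:bulk}

Given $D\subset\Z^2$ and a colouring $\bar\sigma$ of the sites, let $\PP_{D,\bar\sigma}$ be defined like $\PP_N$, except that $\omega$ has law $\phi_D$ and that a site $x$ enclosed by no cluster takes the colour $\bar\sigma_x$. For $D=\Z^2$ and $\bar\sigma\equiv c$, this is $\langle\cdot\rangle_c$.

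\begin{Lemma}\label{lem:local}
Let $k\le3$. Under $\PP_{D,\bar\sigma}$, the joint cumulant of $\eta_{x_1},\dots,\eta_{x_k}$ is at most $C\e^{-c\,\mathrm{diam}\{x_i\}}$ in modulus. It changes by at most $C\e^{-c\ell}$ if $(D,\bar\sigma)$ is modified at distance at least $\ell$ from the $x_i$.
\end{Lemma}

\begin{proof}
The colour of $x$ is determined by $\bar\sigma_x$ and by the coloured clusters enclosing $x$. By (F2), these lie within distance $\ell$ of $x$ with probability at least $1-C\e^{-c\ell}$. The coupling in (F1) gives the second claim. For the first, split the points into two groups at distance $\ell\ge\mathrm{diam}\{x_i\}/2$, and reveal the clusters coming within $\ell/4$ of the first group. With probability at least $1-C\e^{-c\ell}$, they determine its colours and stay at distance $\ell/2$ from the second group. The second claim then shows that the joint moments factorise up to $C\e^{-c\ell}$.
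\end{proof}

Call a cluster \emph{large} if its diameter exceeds $\ell_N:=\log^2N$, and let $\Sm$ be the event that there is no large cluster. Let $\cL$ be a family of disjoint large clusters in $D_N$ with coloured faces, and let $\|\cL\|$ be its number of vertices. It defines $D:=D_N\setminus\cL$ and a colouring $\bar\sigma$, which has $n_2$ sites of colour $2$. Let $\pi(\cL)$ be the probability that the members of $\cL$ are clusters and receive these colours. A small cluster cannot enclose a large one, so by (F1),
\begin{equation}\label{eq:split}
\PP_N[\V=v]=\sum_\cL\pi(\cL)\,\mathsf b(\cL),\qquad\mathsf b(\cL):=\PP_{D,\bar\sigma}[\V=v,\ \Sm],
\end{equation}
where $\cL$ stands for the family of all large clusters. By Lemma~\ref{lem:local}, the first three cumulants of $\V$ under $\PP_{D,\bar\sigma}$ satisfy
\begin{equation}\label{eq:cum}
\begin{gathered}
k_1=n_2+O(\|\cL\|),\qquad k_2=\chi N^2+(\chi'-\chi)n_2+O(N+\|\cL\|),\\ k_3=\chi_3N^2+O(N+\|\cL\|+n_2).
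\end{gathered}
\end{equation}
There is no term of order $N$ in $k_1$ because $\V$ is centred under $\PP_N$.

\begin{Def}[Effective area]
Given a cluster $\cC$, give colour $2$ to its largest bounded face, colour $1$ to its unbounded face, and independent uniform colours to the others. With $\bar\sigma$ the resulting colouring, set $J:=\sum_x\E_{\Z^2\setminus\cC,\bar\sigma}[\eta_x]$.
\end{Def}

By Lemma~\ref{lem:local}, $J=n_2+O(|\cC|)$. If $\cL$ consists of $\cC$ coloured in this way, at distance at least $\ell_N$ from the boundary of the box, then $k_1=J+o(1)$.

\begin{Prop}[Local limit theorem]\label{prop:bulk}
Fix $K$ and assume $\|\cL\|\le KN$. Then $k_2\asymp N^2$ and, with $d:=v-k_1$, uniformly in $\cL$,
\begin{align}
\mathsf b(\cL)&\le CN^{-1}\exp(-hd+k_2h^2/2)&&\text{for all real }|h|\le KN^{-2/3},\label{eq:bulkup}\\
\mathsf b(\cL)&=\frac{1+o(1)}{m\sqrt{2\pi k_2}}\exp\Big(-\frac{d^2}{2k_2}+\frac{k_3d^3}{6k_2^3}\Big)&&\text{if }|d|\le KN^{4/3}.\label{eq:bulkex}
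\end{align}
\end{Prop}

\begin{proof}
Write $\ell=\ell_N$, and let $\bar\V$ be the value of $\V$ on $\bar\sigma$. For complex $|h|\le\ell^{-5}$ and any $D\subset D_N$, set $\Xi(D):=\E_{D,\bar\sigma}[\e^{h(\V-\bar\V)};\Sm]$. We prove by induction on $|D|$ that, for large $N$,
\begin{equation}\label{eq:zero}
\Xi(D)\neq0\quad\text{and}\quad|\Xi(D)/\Xi(D\setminus\{z\})-1|\le\ell^{-2}\ \text{ for all }z\in D.
\end{equation}
Let $Q$ be the square of side $4\lceil\ell\rceil$ centred at $z$. Let $\bar Q$ be the union of $Q$, of the clusters meeting $Q$, and of their bounded faces. Let $F$ be $0$ if one of these clusters is large. Otherwise, let $F$ be the average over the colours of $\e^{h\V'}$, where $\V'$ is the contribution to $\V-\bar\V$ of the sites they enclose. The set $\bar Q$ is connected and has diameter larger than $\ell$, so a small cluster outside it encloses no part of it. Hence $\Xi(D)=\phi_D[F\,\Xi(D\setminus\bar Q)]$, and the same holds for $D\setminus\{z\}$.

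When $F\ne0$, the set $\bar Q$ has $O(\ell^2)$ vertices. Then $F=1+O(\ell^{-3})$, and the induction hypothesis gives $|\Xi(D\setminus\bar Q)|\le C|\Xi(D\setminus\{z\})|$. Couple $\phi_D$ and $\phi_{D\setminus\{z\}}$ as in (F1). With probability at least $1-C\ell^2\e^{-c\ell}$, no large cluster meets $Q$. The two configurations then differ only inside $Q$, and have the same $\bar Q$. Therefore $|\Xi(D)-\Xi(D\setminus\{z\})|\le C\ell^{-3}|\Xi(D\setminus\{z\})|$, which proves~\eqref{eq:zero}.

It follows that $\log\Xi(D)$ is analytic and bounded by $N^2$ on $|h|\le\ell^{-5}$. Since $\Sm$ fails with superpolynomially small probability, conditioning on it changes $k_1,k_2,k_3$ by $o(1)$. By Cauchy's estimates, $\Psi(h):=\log\E_{D,\bar\sigma}[\e^{h\V};\Sm]$ satisfies, for complex $h=O(N^{-2/3})$,
\begin{equation}\label{eq:taylor}
\Psi(h)=k_1h+k_2h^2/2+k_3h^3/6+o(1),\qquad\Psi''(h)=k_2+o(N^2).
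\end{equation}
By finite energy, at least $cN^2$ unit squares have four open sides, except with probability $\e^{-cN^2}$. Given $\omega$, the colours of these squares are uniform and independent of everything else. This gives $k_2\ge cN^2$ and, for real $h=O(N^{-2/3})$ and $|\theta|\le\pi m$,
\[
\big|\E_{D,\bar\sigma}[\e^{(h+i\theta)\V};\Sm]\big|\le C\e^{\Psi(h)-c\theta^2N^2}.
\]
The values of $\V$ are spaced by $1/m$, so Fourier inversion gives~\eqref{eq:bulkup}. For~\eqref{eq:bulkex}, choose the real $h=O(N^{-2/3})$ with $\Psi'(h)=v$. By~\eqref{eq:taylor} and dominated convergence, inversion gives $\mathsf b(\cL)\sim\e^{\Psi(h)-hv}/(m\sqrt{2\pi k_2})$. Minimising the expansion of $\Psi(h)-hv$ yields the stated exponent.
\end{proof}

\section{Analysis of a large cluster}\label{sec:loop}

Let $\mathbf S(\Gamma)$ be the collection of the rescaled objects in Theorem~\ref{th:2}(ii)--(iii), and let $\mathbf S_\infty$ be the limit announced there. Sums over $[\cC]$ run over clusters up to translation. The goal of this section is the following result.

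\begin{Prop}\label{prop:loop}
There are constants $K$ and $\kappa_0$, with $\kappa_0=0$ if $q=2$, such that as $R\to\infty$:
\begin{enumerate}[\upshape(i)]
\item $\sum_{[\cC]:A(\cC)\ge|W|R^2}\phi[\cC]\le CR\,\fn(R)$. The clusters whose largest face has area less than $A(\cC)-KR$ contribute $o(R\,\fn(R))$ to this sum.
\item Let $g$ be continuous with compact support, and $F$ bounded and continuous. In each coloured cluster, choose arbitrarily a circuit $\Gamma$ of diameter at least $\sqrt R$, if there is one. Then, with $\mathrm E$ averaging over the colours,
\[
\frac1{qR\,\fn(R)}\sum_{[\cC]}\phi[\cC]\,\mathrm E\Big[g\Big(\frac{J-|W|R^2}R\Big)F(\mathbf S(\Gamma))\Big]\longrightarrow\e^{\kappa_0}\,\E[F(\mathbf S_\infty)]\int g(x)\e^{-x}\dd x .
\]
Outside a part of vanishing mass, such circuits exist, surround the largest face, and are within Hausdorff distance $C\log^2R$ of $\cC$.
\end{enumerate}
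\end{Prop}

\subsection{Cutting the cluster into four arcs}

Let $Y^{\rm n}$ be the cone spanned by $(2,-1)$ and $(2,1)$, and $Y^{\rm w}$ the one spanned by $(2,-1)$ and $(-1,2)$. Their rotations by multiples of $\pi/2$ are the \emph{narrow} and the \emph{wide} cones. Each wide cone contains two narrow ones. We fix $\delta>0$, small enough in terms of $q$ and $\beta$ for the estimates below, and then $\eps\ll\delta^2$. A vertex $x$ is a \emph{local $Y$-point} of $\hat\cC$ if the part of the body in $B(x,\sqrt\eps R)$ lies in $x+(Y\cup-Y)$.

\begin{Def}[Regular clusters]
A decorated cluster is \emph{regular} if, for some $z$:
\begin{enumerate}[(R1)]
\item its body lies in the $(R,\eps)$-tube with centre $z$, and it has a circuit surrounding $z$;
\item for each narrow or wide cone $Y$, and each point of $z+R\,\partial W$ where the counterclockwise tangent makes an angle at least $1/4$ with $\R^2\setminus Y$, there is a local $Y$-point within distance $\delta R$ of that point.
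\end{enumerate}
\end{Def}

\begin{Lemma}\label{lem:regular}
If $\eps$ is small enough, $\phi[E_R,\ \hat\cC_0\text{ not regular}]\le C\e^{-(2|W|+c)R}$.
\end{Lemma}

\begin{proof}
By Lemmas~\ref{lem:tube} and~\ref{lem:product}, we may assume that $\cC_0$ lies in an $(R,\eps/2)$-tube and that all radii are at most $\eps R/2$. At a polynomial cost we fix the centre $z\in\Z^2$. The area of $\cC_0$ forces a circuit around $z$, so (R1) holds.

Cut the tube into $M\gg1/\delta$ sectors of equal length by $M$ normal segments. Fix a sector $i$ and a cone $Y$ for which (R2) requires something at a point of this sector. Let $Y^-$ be $Y$ with an angle $1/10$ removed on each side. Close the $O(M\eps R)$ edges meeting the segments. Each sector $j$ now contains a cluster $\cC^j\subset\cC_0$ joining two vertices $x_j,x_j'$ at its two ends, and
\[
\sum_j\tau(x_j'-x_j)\ge2|W|R-CR/M^2-CM\eps R .
\]
Set $l:=|x_i'-x_i|\asymp R/M$. Call the new configuration bad if $\cC^i$ has fewer than $cl$ $Y^-$-points at distance at least $l/4$ from $\{x_i,x_i'\}$, or if sector $i$ contains another cluster of diameter at least $l/8$. We use finite energy, \eqref{eq:BK}, (F2), (F4), and Proposition~\ref{prop:renewal}(a) with $t$ dual to $x_i'-x_i$. The probability of obtaining a bad configuration is at most
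\[
R^{CM}\exp\big(-2|W|R+CR/M^2+CM\eps R-cR/M\big),
\]
where $c,C$ do not depend on $M$ or $\eps$. This is small enough if we take $M$ large and then $\eps$ small.

Every fragment of $\cC_0$ in sector $i$ touches one of its ends. So, if the configuration is not bad, $\cC_0$ coincides with $\cC^i$ within distance $2\sqrt\eps R$ of each of these $cl$ points. By Lemma~\ref{lem:clear}, one of them is a local $Y$-point of $\hat\cC_0$, except with conditional probability $C\e^{-cR}$. The bound on $\phi[E_R]$ concludes the proof.
\end{proof}

Let $\hat\cC$ be regular. A segment of length at least $\sqrt\eps R$ between two points of the tube is parallel, up to an angle $O(\sqrt\eps)$, to the corresponding chord of $z+R\,\partial W$. The cone property of a local $Y$-point therefore extends to the whole stretch of the tube along which the tangent makes an angle at least $1/5$ with $\R^2\setminus Y$.

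Suppose that $|z|\le\delta R$. Joining the consecutive local $Y^{\rm n}$-points near the bottom of the tube gives the graph of a $\frac12$-Lipschitz function. It crosses the vertical axis at a point $(0,-h_1)$. The part of $\hat\cC$ between the last of these points with $x_1\le0$ and the next one is an irreducible $Y^{\rm n}$-piece $\gamma_1$, of horizontal length $l_1$. Rotating the construction counterclockwise defines $h_j,\gamma_j,l_j$ for $j=2,3,4$. We call these four positioned pieces the \emph{frame}. The rest of $\hat\cC$ consists of four \emph{arcs}, the $j$-th going from $\gamma_j$ to $\gamma_{j+1}$. Each arc is a piece for a wide cone, which is $Y^{\rm w}$ for $j=1$. By (R2), the $\gamma_j$ and the irreducible pieces of the arcs have size at most $C\delta R$. In a cycle there are as many junctions as pieces, so
\begin{equation}\label{eq:cycle}
w(\hat\cC)=\prod_{j=1}^4\bar w(\gamma_j)\,\bar w(\text{arc }j).
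\end{equation}
The \emph{polygon} of $\hat\cC$ joins the consecutive junctions of all these irreducible pieces. Let $A_0$ be its area, and let $\Theta:=\sum|X(\gamma)|^2$, the sum running over the same pieces. The convex hulls of the pieces meet only at junctions, and a circuit of $\cC$ either lies in one piece or visits all junctions. It follows that $|\cC|\le C\Theta$ and that
\begin{equation}\label{eq:areas}
A(\cC),\ J\text{ and the area of the largest face are all }A_0+O(\Theta).
\end{equation}

Set $b:=R^{1/4}$. Call $\hat\cC$ \emph{centred} if, in addition, $|h_1-h_3|\le b$ and $|h_2-h_4|\le b$. This forces $|z|=O(\delta^2R)$. Let $\mathsf N$ be the number of centred translates of $\hat\cC$. Moving the origin to $o=(o_1,o_2)$ gives a centred cluster exactly when $\|o-(F_1(o_2),F_2(o_1))\|_\infty\le b/2$, where $F_1$ and $F_2$ are the averages of two opposite Lipschitz functions. The map $o\mapsto(F_1(o_2),F_2(o_1))$ is a $\frac12$-contraction near $z$, and has a fixed point $o^*$. The condition holds if $\|o-o^*\|_\infty\le b/3$, and fails if $\|o-o^*\|_\infty>b$. Hence
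\begin{equation}\label{eq:N}
\begin{gathered}
\mathsf N\ge b^2/3\text{ always, and }\mathsf N\sim b^2\text{ if $\hat\cC$ is centred and}\\ \text{the four Lipschitz functions vary by $o(b)$ on $[-2b,2b]$.}
\end{gathered}
\end{equation}

\subsection{The arcs as Markov chains}

We describe the first arc; the others are its rotations. We use the \emph{time} $s=x_1+x_2$ and the \emph{height} $y=(x_2-x_1)/2$, measured from the start of the arc. These coordinates preserve area. An irreducible wide piece has a duration $T\ge1$, a height increment $\zeta\in\Z+T/2$, and a diameter $O(T)$.

Parametrise $\partial W$ near the first quadrant by $t(u)=(f(u)-u/2,\,f(u)+u/2)$, so that $t(u)\cdot X=f(u)T+u\zeta$. The function $f$ is even and analytic near $[-\tau_0,\tau_0]$, and $p:=-f'$ has positive derivative. We have $f(\tau_0)=\tau_0/2$, $p(\tau_0)=1/2$ and, with $U:=4\tau_0^2-|W|$,
\begin{equation}\label{eq:f}
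\int_{-\tau_0}^{\tau_0}f\dd u=\frac{|W|}4+\frac{\tau_0^2}2,\qquad\int_{-\tau_0}^{\tau_0}u\,p\dd u=\frac{|W|}4-\frac{\tau_0^2}2,\qquad\int_{-\tau_0}^{\tau_0}u^2p'\dd u=\frac U2 .
\end{equation}
The first identity expresses the area of a quarter of $W$, and the others follow by integration by parts. Let $\mathsf p_u:=\mathsf p_{t(u)}^{Y^{\rm w}}$ and $\mu(u):=\mathsf p_u[T]$, which is even. Differentiating in $u$ gives
\begin{equation}\label{eq:moments}
\mathsf p_u[\zeta-pT]=0,\qquad\mathsf p_u[(\zeta-pT)^2]=p'\mu,\qquad\mathsf p_u[T(\zeta-pT)]=\mu'.
\end{equation}

Consider the frame of a centred regular cluster. It prescribes the duration $n_j$ and the final height $y_j$ of each arc. Set
\[
L:=\sum_jl_j,\qquad r:=\frac1{8\tau_0}\sum_jn_j,\qquad\Delta:=\frac{h_1-h_2+h_3-h_4}4 .
\]
Then $L$, $r-R$ and $\Delta$ are $O(\delta R)$, and we only consider frames with this property. Also,
\begin{equation}\label{eq:ny}
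n_j=2\tau_0r+O(b+L),\qquad y_j=(-1)^{j+1}\Delta+O(b+L).
\end{equation}
For an arc of duration $n$, put $u(s):=(s-n/2)/r$. The signed area between its polygon and its chord is $\cA=r\sum_iu(\bar s_i)\zeta_i$, where $\bar s_i$ is the middle time of the $i$-th piece. For $0\le s<n$ and $T\le C\delta R$, define
\[
k(s,\gamma):=\bar w(\gamma)\exp\Big(u\big(s+\tfrac T2\big)\zeta+\int_s^{s+T}f(u(s'))\dd s'\Big)\sqrt{\frac{\mu(u(s))}{\mu(u(s+T))}} .
\]
With $u=u(s)$, a Taylor expansion gives
\[
k(s,\gamma)=\mathsf p_u(\gamma)\Big(1+\frac T{2r}\Big(\zeta-pT-\frac{\mu'}\mu\Big)+O\big(R^{-2}T^4\e^{C\delta T}\big)\Big).
\]
By~\eqref{eq:moments}, the term of order $1/r$ has mean zero, so $\sum_\gamma k(s,\gamma)=1+O(R^{-2})$. Normalising $k$ defines a Markov chain of pieces, stopped when its time reaches or exceeds $n$. Let $\bP$ be the law of four such independent chains. The square roots telescope, and $\mu(u(0))=\mu(u(n))$. Thus an arc of duration exactly $n$ satisfies
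\begin{equation}\label{eq:arc}
\bar w(\text{arc})\,\e^{\cA/r}=(1+O(1/R))\exp\Big(-\int_0^nf(u(s))\dd s\Big)\bP[\text{arc}].
\end{equation}

Cut the octagon spanned by the endpoints of the $\gamma_j$ into eight triangles with apex $0$. The triangle on $\gamma_j$ has area $h_jl_j/2$. Suppose that the first arc has displacement $(D_1,D_2)$ and that its endpoints are at distances $a,a'$ from the two axes. Its triangle then has area $(D_1D_2+aD_2+a'D_1)/2$, and $D_1D_2=n_1^2/4-y_1^2$. The eight distances of type $a,a'$ add up to $L$. Therefore
\begin{equation}\label{eq:A0}
A_0=\sum_j\Big(\cA_j+\frac{n_j^2}8-\frac{y_j^2}2\Big)+\tau_0rL+O\big(L(b+L+|\Delta|)\big).
\end{equation}
The function $x\mapsto x^2/2-\int_{-x}^xf$ has value $-|W|/4$ and derivative $0$ at $\tau_0$. Also, $\mathsf p^{\rm n}(\gamma_j):=\bar w(\gamma_j)\e^{\tau_0l_j}$ is a probability measure by Proposition~\ref{prop:renewal}(b). Combining \eqref{eq:cycle} and \eqref{eq:ny}--\eqref{eq:A0}, and writing $A_0=|W|R^2+xR$, we obtain the main formula of this section:
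\begin{equation}\label{eq:master}
w(\hat\cC)=\exp\Big(-2|W|R-\frac{xR}r-\frac{|W|(r-R)^2+2\Delta^2}r+\mathrm{err}\Big)\prod_j\mathsf p^{\rm n}(\gamma_j)\ \bP[\text{arcs}].
\end{equation}
Here $|\mathrm{err}|\le C(b+L)(b+L+|\Delta|)/R\le C+C\delta L+\Delta^2/r$.

\paragraph{Behaviour under $\bP$.} The durations have uniform exponential tails. Let $y(s)$ be the height of the polygon and $\tilde y(s):=y(s)-\int_0^sp(u(s'))\dd s'$. The curve subtracted here is a translate of an arc of $r\,\partial W$, and ends at height $0$. The expansion of $k$ has two consequences.
\begin{enumerate}[(A)]
\item In a time window of length at most $R^{1/3}$ around $s$, the pieces can be coupled with independent pieces of law $\mathsf p_{u(s)}$, with failure probability $O(R^{-1/3})$.
\item At junction times, $\tilde y$ is a martingale up to a total drift $O(1)$, with conditional variances $p'\mu+O(1/R)$. In particular, with probability tending to $1$, all durations are at most $\log^2R$, and $|\tilde y(s)-\tilde y(s')|\le C(1+|s-s'|^{1/2})\log^2R$ for all $s,s'$.
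\end{enumerate}

A sequence of frames \emph{converges} if the $\gamma_j$ are fixed up to translation, $(r-R)/\sqrt R\to\mathsf r$ and $\Delta/\sqrt R\to\mathsf d$. In each arc fix a time $s_j$, equal to a fixed proportion of $n_j$. Let $\mathbf Z$ consist of the following three components, taken for the four arcs:
\begin{enumerate}[(Z1)]
\item the process $\tilde y/\sqrt R$, as a function of $s/n_j$;
\item the process $t\mapsto R^{-1/3}(\tilde y(s_j+tR^{2/3})-\tilde y(s_j))$, which is one-sided if $s_j\in\{0,n_j\}$;
\item the sequences of pieces read from the two ends.
\end{enumerate}
By (B) and the martingale invariance principle, (Z1) and (Z2) have independent limits under $\bP$. The limit of (Z1) is $B_j(p(u))$, where the $B_j$ are independent standard Brownian motions indexed by $[-\frac12,\frac12]$ and started from $0$. The limit of (Z2) consists of Brownian motions of variance $\lim p'(u(s_j))$. By~\eqref{eq:f} and~\eqref{eq:A0},
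\[
R^{-3/2}(A_0-|W|r^2)\ \text{ converges jointly to }\ \mathcal I:=\sum_j\int u\dd B_j(p(u)).
\]
The variable $\mathcal I$ has variance $2U$. It is independent of the $B_j(\frac12)$, since $\int up'\dd u=0$.

Let $\Hit$ be the event that each arc ends exactly at $(n_j,y_j)$.

\begin{Lemma}[Local limit theorem for the arcs]\label{lem:arcs}
\begin{enumerate}[\upshape(i)]
\item For all frames, all $a$, and every event $E$ depending on the pieces of one arc that start before time $2n_j/3$,
\[
\bP\big[E,\ \Hit,\ A_0\in[a,a+R]\big]\le CR^{-5/2}\,\bP[E].
\]
\item Let the frames converge, and let $g\ge0$ be continuous with compact support. The measures $R^{5/2}\,\bE[g((A_0-|W|R^2)/R);\ \Hit,\ \mathbf Z\in\cdot\,]$ converge weakly to a measure of mass
\[
\frac{\int g}{\mu(\tau_0)^4}\cdot\frac{\e^{-2\mathsf d^2}}{(2\pi)^2}\cdot\frac{\e^{-|W|^2\mathsf r^2/U}}{\sqrt{4\pi U}} .
\]
After normalisation, its three components are independent. In \textup{(Z1)}, the $B_j$ are conditioned on $B_j(\frac12)=(-1)^{j+1}\mathsf d$ and $\mathcal I=-2|W|\mathsf r$. The limit of \textup{(Z2)} is unchanged. In \textup{(Z3)}, the pieces are independent, with law $\mathsf p_{-\tau_0}$ at the start and $\mathsf p_{\tau_0}$ at the end.
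\end{enumerate}
\end{Lemma}

The reflection $s\mapsto n-s$ is a lattice symmetry preserving $\bar w$ and $\cA$. By~\eqref{eq:arc}, (i) therefore also applies to arcs read backwards. We use this, without further mention, to transfer estimates from $\bP$ to the measures in (ii).

\begin{proof}
Consider one arc, and let $|\theta|\le\pi$ and $|\theta'|\le M$. We have $\theta y(n)+\theta'\cA/R=\sum_i\nu(\bar s_i)\zeta_i$, with $\nu(s)=\theta+\theta'(s-n/2)/R$. Given the junction times, the pieces are independent. A piece with $T=1$ has $\zeta=\frac12$ and $\zeta=-\frac12$ with probability at least $c$ each. It thus contributes to the characteristic function a factor of modulus at most $\exp(-c\,\mathrm{dist}(\nu,2\pi\Z)^2)$. There is an interval of length $cR$ in $[3n/4,n]$ on which this distance is at least $c(|\theta|+|\theta'|)$, where $c$ depends on $M$. It contains $cR$ such pieces, except with probability $\e^{-cR}$. Hence
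\begin{equation}\label{eq:fourier}
\big|\bE\big[\e^{i\theta y(n)+i\theta'\cA/R};\ n\text{ is a junction time}\big]\big|\le C\e^{-cR(\theta^2+\theta'^2)},
\end{equation}
and this also holds conditionally on the pieces that start before time $2n/3$. Bound $\1_{[0,1]}$ by an integrable function whose Fourier transform has compact support. Inversion in the five variables $\theta_1,\dots,\theta_4,\theta'$ gives (i).

Tightness in (ii) follows from (i). It thus suffices to test against functions $G(\mathbf Z)$ of the following form: the indicator that the first and last $k$ pieces take given values, times $\exp(i\,\cdot)$ of a finite linear combination of values of (Z1) and (Z2). By (i), we may replace $g$ by a function with compactly supported Fourier transform, close to it for the norm $\sum_l\sup_{[l,l+1]}|\cdot|$. Inserting $G$ changes $\nu$ by $O(R^{-1/2})$, except on $O(R^{2/3})$ pieces, so~\eqref{eq:fourier} persists. By dominated convergence, it remains to find the limit of the Fourier integrand when $\sqrt R\,\theta_j$ and $\sqrt R\,\theta'$ are fixed.

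Up to $o(1)$, the variables (Z1), (Z2) and $R^{-3/2}A_0$ do not depend on the first $k$ pieces, nor on the pieces after time $n_j-R^{1/4}$. By (A) and the renewal theorem, given the past at that time, $n_j$ is a junction time with probability tending to $1/\mu(\tau_0)$, and the $k$ pieces preceding it are then asymptotically independent with law $\mathsf p_{\tau_0}$. The integrand therefore converges to $\mu(\tau_0)^{-4}$ times the corresponding transform of the limit objects. Inverting it gives the conditional law in the statement, times the density of $((B_j(\frac12))_j,\mathcal I)$ at the prescribed point.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:loop}}

By (F2), clusters with $|\cC|>R^{5/4}$ are negligible. The other clusters in the proposition have $A(\cC)\ge|W|R^2-R^{3/2}$. By Lemma~\ref{lem:regular}, we may therefore keep only regular decorated clusters. By Lemma~\ref{lem:product}, this replaces $q^{-1}\sum_{[\cC]}\phi[\cC]$ by the sum of $w(\hat\cC)/\mathsf N$ over centred regular clusters.

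To choose a frame, one chooses the four pieces $\gamma_j$, then one of $l_j$ positions for each of them across its axis, and finally the $h_j$, each in a translate of $\Z$. The map $(h_j)\mapsto(h_1-h_3,h_2-h_4,r,\Delta)$ is affine with Jacobian $1/(2\tau_0)$. The sum over $(h_j)$ is thus a Riemann sum for
\begin{equation}\label{eq:jac}
8\tau_0\,b^2R\iint\dd\mathsf r\dd\mathsf d .
\end{equation}

\paragraph{Step 1: the upper bound.} We first discard the clusters with $\Theta>K'R$, for a large constant $K'$. By~\eqref{eq:areas}, the clusters considered have $-x\le C+C\Theta/R$ in~\eqref{eq:master}. Those with $\Theta>K'R$ thus have total weight at most $R^C\e^{-2|W|R}$ times the expectation of $\e^{C\delta L+C\Theta/R}\1_{\Theta>K'R}$, under $\bP$ and $\mathsf p^{\rm n}$ restricted to $L\le C\delta R$. There are $O(R)$ pieces, with exponential tails and size at most $C\delta R$. So $\e^{C\delta L+C\Theta/R}$ is bounded in $L^2$ if $\delta$ is small, while $\{\Theta>K'R\}$ has superpolynomially small probability. These clusters therefore contribute $o(R\,\fn(R))$.

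For the remaining clusters in (i), $x\ge-C$. Apply Lemma~\ref{lem:arcs}(i) to each window $x\in[l,l+1]$, and sum~\eqref{eq:master} using~\eqref{eq:N} and~\eqref{eq:jac}. We get $CR^{-3/2}\e^{-2|W|R}$. Together with~\eqref{eq:areas}, this proves (i). The same bound justifies dominated convergence in the next step.

\paragraph{Step 2: gluing.} We now compute the limit in (ii) with $A_0$ in place of $J$. Take converging frames, and arcs distributed as in Lemma~\ref{lem:arcs}(ii). Call the arcs \emph{compatible} if, within distance $2\sqrt\eps R$ of each of its ends, every arc lies in the narrow cone at that end (forward at its start, backward at its end). This is necessary for them to come from a regular cluster with this frame.

Up to an event of vanishing mass, it is also sufficient. Indeed, by (B) the arcs stay within $o(R)$ of $R\,\partial W$, so the eight parts meet only at their endpoints and (R1) holds. The junctions inside the arcs are local points for the wide cones. Next, prescribe a time at which the mean direction makes an angle at least $1/5$ with the complement of a narrow cone. By (A), Proposition~\ref{prop:renewal}(c) and the ergodic theorem, with probability tending to $1$ some junction within $R^{1/10}$ of this time has the narrow cone property up to distance $R^{1/5}$. By (B), it is a local point for this cone. Finitely many such times give (R2). The times at distance $3b$ from the ends give the flatness required in~\eqref{eq:N}, so that $\mathsf N\sim b^2$.

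Up to mass $C\e^{-ck}$, compatibility is decided by the first and last $k$ pieces of the arcs. In the limit it is therefore independent of (Z1) and (Z2). By lattice symmetry its probability is $(\pi^+\pi^-)^4$, where $\pi^\pm$ refer to $Y^{\rm n}\subset Y^{\rm w}$ and $t=(\tau_0,0)$. Summing over the $\gamma_j$ and their positions gives $\mathsf p^{\rm n}[l_1]^4$. By Proposition~\ref{prop:renewal}(c),
\[
\pi^+\pi^-\,\mathsf p^{\rm n}[l_1]=\mu(\tau_0),
\]
so these factors cancel the factor $\mu(\tau_0)^{-4}$ of Lemma~\ref{lem:arcs}. By~\eqref{eq:master} and~\eqref{eq:jac}, the sum of $g(x)w(\hat\cC)/\mathsf N$ is asymptotic to $R^{-3/2}\e^{-2|W|R}\int g(x)\e^{-x}\dd x$ times
\[
\frac{8\tau_0}{(2\pi)^2\sqrt{4\pi U}}\iint\exp\Big(-4\mathsf d^2-\frac{4\tau_0^2|W|}U\,\mathsf r^2\Big)\dd\mathsf r\dd\mathsf d=\frac1{4\pi^{3/2}|W|^{1/2}} .
\]
This is the constant in~\eqref{eq:n}.

The computation also gives the limit law. Write $B_j(p)=(-1)^{j+1}\mathsf d\,(p+\frac12)-\mathsf B_j(p)$. Take $\mathsf r$ and $\mathsf d$ centred Gaussian with variances $1/(2|W|)$ and $1/8$, and $\mathsf B_j$ standard Brownian bridges, all independent. The limit law is obtained by conditioning them on
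\begin{equation}\label{eq:constraint}
2|W|\,\mathsf r+\sum_j\int_{-\tau_0}^{\tau_0}\mathsf B_j(p(u))\dd u=0 .
\end{equation}
The limit of (Z2) is independent of these variables. Finally, by (B), every circuit of diameter at least $\sqrt R$ visits all junctions. It is thus within distance $C\log^2R$ of the polygon and of $\cC$, and $R_\Gamma=R+O(1)$.

\paragraph{Step 3: the effective area.} For a site $x$, subtract from $\E_{\Z^2\setminus\cC,\bar\sigma}[\eta_x]$ the area of the part of its unit square lying inside the polygon. Attribute the result to the piece whose convex hull is closest to $x$, sharing ties equally. This gives $J-A_0=\sum_i\iota_i$, with one term per piece. By Lemma~\ref{lem:local}, $|\iota_i|\le C|X_i|^2$. Suppose that piece $i$ is at least $k$ pieces away from the ends of its arc. Then the $2k+1$ pieces around it, with the colours of their faces, determine $\iota_i$ up to $C|X_i|^2\e^{-ck}$, because the rest of the cluster is at distance at least $ck$.

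The same definition makes sense for a two-sided chain of independent pieces of law $\mathsf p_u$, with colour $2$ on its left and colour $1$ on its right. Let $\bar\iota(u)$ be the mean of $\iota_0$ for this chain; it is continuous in $u$. Cut the arcs into time windows of length $R^{1/4}$, apply (A) and the law of large numbers in $L^1$ in each window, and let $k\to\infty$. We find that, in probability,
\begin{equation}\label{eq:kappa0}
\frac{J-A_0}R\longrightarrow\kappa_0:=4\int_{-\tau_0}^{\tau_0}\frac{\bar\iota(u)}{\mu(u)}\dd u .
\end{equation}
Since $|J-A_0|\le CK'R$ by Step 1, replacing $A_0$ by $J$ amounts to replacing $g$ by $g(\cdot+\kappa_0)$. This produces the factor $\e^{\kappa_0}$.

Let $q=2$. Rotating the two-sided chain by $\pi$ and reversing its orientation preserves its law and exchanges its two sides. Exchanging the two colours maps $\eta_x$ to $1-\eta_x$. Together, these operations change the sign of $\iota_0$, so $\bar\iota=0$ and $\kappa_0=0$.

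\paragraph{Step 4: the shape.} Let $\mathbf n_p:=(p+\frac12,p-\frac12)$, so that $\mathbf n_p\cdot x=ps-y$. As $p$ runs over $[-\frac12,\frac12]$, these are the outer normals of the first arc. By strict convexity, the maximum of $\mathbf n_p\cdot x$ on the polygon is attained within $O(R^{3/4})$ of the time where $p(u(s))=p$. By tightness of (Z1), it equals the value at that time up to $o(\sqrt R)$, uniformly in $p$. In particular, $\Gamma$ is within $o(\sqrt R)$ of the boundary of its convex hull, and the statement on the Hausdorff distance follows from the one on $H$.

Since $h_1=\tau_0r+\Delta+O(b)$, the support function of $\Gamma$ is $R\tau+\sqrt R(\mathsf r\tau+\xi_0+o(1))$. Here $\xi_0$ is the positively homogeneous function given by $\xi_0(\mathbf n_p)=-2p\,\mathsf d+\mathsf B_1(p)$ for the first arc, and similarly for the others, with alternating signs in front of $\mathsf d$.

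For functions on the circle, let $Q(\varphi,\psi):=\int(\varphi'\psi'-\varphi\psi)\dd\vartheta$ and $Q(\varphi):=Q(\varphi,\varphi)$. Then $Q(\varphi,\tau)=-\int\varphi\,(\tau+\tau'')\dd\vartheta$ and $Q(\tau)=-2|W|$. Arc length on $\partial W$ is $(\tau+\tau'')\dd\vartheta=|\mathbf n_p|\dd u$, so~\eqref{eq:constraint} says that $Q(\mathsf r\tau+\xi_0,\tau)=0$. For elements of the Cameron--Martin space, the change of variables $\mathrm d\vartheta=\mathrm dp/|\mathbf n_p|^2$ and an integration by parts give $Q(\xi_0)=8\mathsf d^2+\sum_j\int(\mathsf B_j')^2\dd p$. Under the constraint,
\[
Q(\mathsf r\tau+\xi_0)=2|W|\mathsf r^2+8\mathsf d^2+\sum_j\int(\mathsf B_j')^2\dd p ,
\]
which is the squared Cameron--Martin norm of the law found in Step 2.

The functions $\mathsf r\tau+\xi_0$ form a complement of $\mathrm{span}(\cos,\sin)$ in $H^1$. Centring at $z_\Gamma$ removes the first harmonics, which lie in the kernel of $Q$. So the limit $\xi$ is the centred Gaussian process whose Cameron--Martin space is $\{\varphi\in H^1:\varphi\perp\cos,\sin;\ Q(\varphi,\tau)=0\}$, with scalar product $Q$. Let $G_\vartheta$ be the sum of the last two terms of~\eqref{eq:cov}, as a function of $\vartheta'$. A Fourier expansion gives $Q(G_\vartheta,\varphi)=\varphi(\vartheta)$ whenever $\varphi\perp\cos,\sin$. Hence $G_\vartheta+\tau(\vartheta)\tau/(2|W|)$ belongs to this space and is its reproducing kernel. This proves~\eqref{eq:cov}.

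\paragraph{Step 5: the cube-root scale.} Choose $s_j$ in (Z2) so that the mean curve has, in the limit, normal $e_{\vartheta_0}$ at that time. If $\vartheta_0\in\frac\pi2\Z$, use the two adjacent ends. Let $p$ and $p'$ be evaluated there. At scale $R^{2/3}$, the increment $y(s_j+s)-y(s_j)-ps$ is a Brownian motion of variance $p'$ plus $p's^2/(2R)$, up to $o(R^{1/3})$. The tangential and outer normal coordinates are asymptotically $|\mathbf n_p|s$ and $-(y-ps)/|\mathbf n_p|$. In these coordinates, the variance per unit length and the curvature of $\partial W$ are both equal to $p'/|\mathbf n_p|^3=1/\varrho$. The scaling of Theorem~\ref{th:2}(iii) therefore gives $B(t)-t^2/2$. By Step 4, the time of $P$ is $s_j+O(\sqrt R)$ in probability. As $\sqrt R=o(R^{2/3})$, recentring at $P$ does not affect the limit.

Fix $\eta>0$. By Doob's inequality on dyadic scales and tightness of (Z1), we have $|\tilde y(s)-\tilde y(s_j)|\le\eta(s-s_j)^2/R$ for all $|s-s_j|\ge K''R^{2/3}$, with probability close to $1$ when $K''$ is large. Outside a compact window, the rescaled circuit thus lies below a fixed downward parabola. So its convex hull converges to the region under $\widehat B$, and the endpoints of the side met by the ray are tight. The ray becomes the vertical axis, so any limit of these endpoints is a pair of contact points $t_-\le0\le t_+$ on one supporting line. Almost surely, $0$ is not a contact point and no supporting line has three contact points. This holds for Brownian motion~\cite{Gro83}, and transfers by local absolute continuity. Hence $[t_-,t_+]$ is the interval in the theorem, and $\mathsf{FL}$ and $\mathsf{LR}$ converge as stated. \qed

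\section{Proof of the main results}\label{sec:main}

Set $\bar v:=\max(v,N^{4/3})$ and $h_0:=K_1/\sqrt{\bar v}$, where $K_1$ is a large constant. Define
\[
I(d):=\max_{0\le h\le h_0}\big(hd-\chi N^2h^2/2\big),\qquad\Phi(a):=2\sqrt{|W|a}+I(v-a),\qquad\Phi_*:=\min_{a\ge0}\Phi(a).
\]
For $v\ge0.9\,v_c$, $R$ is given by~\eqref{eq:R}, and we put $a_v:=|W|R^2\asymp v$. Note that $cN^{2/3}\le R\le CN$ and $N-2\tau_0R\ge cN$.

\begin{Lemma}\label{lem:phi}
\begin{enumerate}[\upshape(a)]
\item $\mathsf G+\mathsf D\ge cN^{-1}\e^{-\Phi_*}$. If $v\ge0.9\,v_c$, then $\mathsf D\asymp N^2R^{-5/2}\e^{-\Phi(a_v)}$.
\item For each $\eta>0$, $\Phi(a)\ge\Phi_*+c\sqrt{\bar v}$, unless $v\le2v_c$ and $a\le\eta\bar v$, or $v\ge0.9\,v_c$ and $|a-a_v|\le\eta a_v$.
\item In the last case, if $\eta$ is small, $\Phi(a)\ge\Phi(a_v)+c|a-a_v|/N-C$.
\end{enumerate}
\end{Lemma}

\begin{proof}
We have $\Phi'(a)=\sqrt{|W|/a}-\min\{h_0,(v-a)_+/(\chi N^2)\}$. So $\Phi$ is increasing for $a\ge v$, and strictly concave where the minimum equals $h_0$. In between, it equals $2\sqrt{|W|a}+(v-a)^2/(2\chi N^2)$. The only possible local minimum of this function on $(0,\infty)$ is given by the larger root of~\eqref{eq:R}, and it lies in the middle region if $K_1$ is large. The difference $v^2/(2\chi N^2)-\Phi(a_v)$ vanishes at $v_c$ and has derivative $a_v/(\chi N^2)$ in $v$. If the concave region is not empty, then $v=\bar v>2v_c$ and $\Phi(0)\ge h_0v/2\ge2\Phi(v)$. Hence the minimiser is $0$ for $v<v_c$ and $a_v$ for $v>v_c$, which gives (a).

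The function $\Phi(\bar v\,\cdot)/\sqrt{\bar v}$ depends continuously on $(v/\bar v,N^2/\bar v^{3/2})\in[0,1]^2$, and when this pair is $(1,0)$ its only minimiser is $1$. So (b) follows by compactness. In (c), $\Phi''\ge c/N^2$ in the middle region. In the other two regions, $|\Phi'|\ge c/R$ and $\Phi'$ has the sign of $a-a_v$.
\end{proof}

\begin{proof}[Proof of Theorems~\textup{\ref{th:1}} and~\textup{\ref{th:2}}]
We evaluate~\eqref{eq:split}. A contribution is \emph{negligible} if it is $o(\mathsf G+\mathsf D)$. By~\eqref{eq:BK} and (F2),
\[
\sum_\cL\pi(\cL)\e^{c\|\cL\|}\le\sum_{k\ge0}(CN^2\e^{-c\ell_N})^k\le2 .
\]
Since $\Phi_*\le2\sqrt{|W|v}$, we may assume that $\|\cL\|\le K_2\sqrt{\bar v}$ for a large constant $K_2$. Then~\eqref{eq:cum} and~\eqref{eq:bulkup}, used with $h=0$ if $n_2\ge v$, give
\begin{equation}\label{eq:b}
\mathsf b(\cL)\le CN^{-1}\e^{-I(v-n_2)},\qquad\text{where }n_2\le\sum_{\cC\in\cL}A(\cC).
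\end{equation}
Proposition~\ref{prop:loop}(i) and (F2) give the first of the following bounds, for all $a\ge0$. The second is its geometric mean with (F2).
\begin{equation}\label{eq:tail}
\phi[A(\cC_0)\ge a]\le C\e^{-2\sqrt{|W|a}},\qquad\phi[A(\cC_0)\ge a,\ \cC_0\text{ large}]\le C\e^{-\sqrt{|W|a}-c\ell_N}.
\end{equation}

\emph{No large cluster.} By~\eqref{eq:cum} and~\eqref{eq:bulkex}, this term is $(1+o(1))\mathsf G$ if $v\le2v_c$. Otherwise it is negligible, by~\eqref{eq:b} and Lemma~\ref{lem:phi}(b). Since $\Gamma$ is an open circuit, $\Drop$ does not occur.

\emph{Several large clusters.} Let their areas be the integers $A_1\ge\dots\ge A_k$. Then $2\sqrt{A_1}+\sum_{i\ge2}\sqrt{A_i}\ge2(\sum_iA_i)^{1/2}$. Apply~\eqref{eq:BK}, with the first bound of~\eqref{eq:tail} for $A_1$ and the second for the other areas. By~\eqref{eq:b}, the contribution is at most $CN^4\e^{-\Phi_*}\sum_{k\ge2}(CN^4\e^{-c\ell_N})^{k-1}$, which is negligible.

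\emph{One large cluster: localisation of its area $a$.} If $a\le\eta\bar v$ with $\eta$ small, then $I(v-a)\ge I(v)-h_0a\ge\Phi_*-\sqrt{|W|a}$. These clusters are negligible by the second bound of~\eqref{eq:tail}. By the first bound and Lemma~\ref{lem:phi}(b), we may then assume that $v\ge0.9\,v_c$ and $|a-a_v|\le\eta a_v$. In this range, write $R_a:=\sqrt{a/|W|}$. Suppose that a set of clusters satisfies, for each $a$,
\begin{equation}\label{eq:theta}
\sum_{\cC:\,A(\cC)\in[a,a+R]}\phi_{D_N}[\cC]\le\theta N^2R\,\fn(R_a).
\end{equation}
By~\eqref{eq:b} and Lemma~\ref{lem:phi}(a),(c), it contributes at most $C\theta\mathsf D$. Its part with $|A(\cC)-a_v|\ge K_3N$ contributes at most $C\theta\e^{-cK_3}\mathsf D$.

\emph{Clusters near the boundary.} We claim that the clusters coming within $\ell_N$ of the boundary satisfy~\eqref{eq:theta} with $\theta=o(1)$. Fix a small $\eps'>0$. The event that $\cC_x$ has area at least $a$ and lies in no $(R_a,\eps')$-tube is increasing, so Lemma~\ref{lem:tube} bounds it under $\phi_{D_N}$ too. For the other clusters, the centre of the tube is within $C\eps'R$ of the boundary of $[\tau_0R_a,N-\tau_0R_a]^2$. Each of them therefore lies in one of $CN/(\eps'R)$ fixed $(R_a,2\eps')$-tubes.

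Given that $\cC$ is a cluster, it is the only large one with probability at least $1/2$. So the sum of $\phi_{D_N}[\cC]$ over one tube is at most twice the probability that this tube contains a connected open subgraph of area at least $a$. This event is increasing, so we may bound it under $\phi$. By Lemma~\ref{lem:tube}, we may assume that the cluster of the subgraph lies in an $(R_a,\eps')$-tube. The centre of the latter is within $C\eps'R$ of the given one, which leaves $C(\eps'R)^2$ translates per class. By Proposition~\ref{prop:loop}(i), we get~\eqref{eq:theta} with $\theta\le C\eps'+o(1)$, where $C$ does not depend on $\eps'$. This proves the claim.

\emph{The main term.} For the remaining clusters, $\phi_{D_N}[\cC]\sim\phi[\cC]$ by Lemma~\ref{lem:product}. By Proposition~\ref{prop:loop}(i), they satisfy~\eqref{eq:theta} with $\theta=O(1)$, and we may assume that the largest face has area at least $A(\cC)-CR$. If the colour of this face is not $2$, then $n_2\le CR$ and $\mathsf b(\cL)\le C\e^{-\Phi_*}$, so the contribution is negligible by~\eqref{eq:tail}. Its colour is $2$ with probability $1/q$, and then $J=A(\cC)+O(R)$. Up to an error $C\e^{-cK_3}\mathsf D$, we may thus restrict the sum to $J=a_v+x$ with $|x|\le K_3N$.

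Put $\Sigma:=\chi N^2+(\chi'-\chi)a_v$ and $d_0:=v-a_v=\chi N^2/R$. By~\eqref{eq:cum} and~\eqref{eq:bulkex},
\[
\mathsf b(\cL)=\frac{1+o(1)}{m\sqrt{2\pi\Sigma}}\exp\Big(-\frac{(d_0-x)^2}{2\Sigma}+\frac{\chi_3N^2}{6R^3}\Big).
\]
The main term depends on the cluster only through $x$, and its logarithmic derivative is $O(1/R)$. Cut the range of $x$ into intervals of length of order $R$, and apply Proposition~\ref{prop:loop}(ii) to each of them. The convergence is uniform over the intervals, because the rescaled test functions are equicontinuous and the limit measure has a density. By the convergence of the shape, all classes but a vanishing proportion have $(1+o(1))(N-2\tau_0R)^2$ allowed translates, and none has more than $(N+1)^2$. Since $N^3=o(R^5)$,
\[
\fn\big(\sqrt{(a_v+x)/|W|}\big)\sim\fn(R)\exp\Big(-\frac xR+\frac{x^2}{4a_vR}\Big).
\]
The contribution is therefore asymptotic to
\[
\frac{\e^{\kappa_0}}m(N-2\tau_0R)^2\,\fn(R)\,\e^{\chi_3N^2/(6R^3)}\int_{-K_3N}^{K_3N}\exp\Big(-\frac xR+\frac{x^2}{4a_vR}-\frac{(d_0-x)^2}{2\Sigma}\Big)\frac{\mathrm dx}{\sqrt{2\pi\Sigma}} .
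\]
The integrand is a Gaussian function of width of order $N$, centred at $O(R)$. Its integral over $\R$ is asymptotic to
\[
\Big(1-\frac{\chi N^2}{2|W|R^3}\Big)^{-1/2}\exp\Big(-\frac{\chi N^2}{2R^2}+\frac{(\chi'-\chi)|W|}2\Big).
\]
Letting $K_3\to\infty$, the configurations with a large cluster contribute $\mathsf D+o(\mathsf G+\mathsf D)$, where
\begin{equation}\label{eq:kappa}
\kappa:=\exp\big(\kappa_0+\tfrac12(\chi'-\chi)|W|\big).
\end{equation}
For $q=2$ we have $\kappa_0=0$ and $\chi'=\chi$, so $\kappa=1$.

In the main term, the sites of the largest face that are enclosed by no small cluster form a connected set of colour $2$, of diameter of order $R$. So $\Gamma$ is an open circuit of diameter at least $cR$. Hence $\Gamma\subset\cC$ and $\Drop$ occurs. This proves Theorem~\ref{th:1}.

Under the assumption of Theorem~\ref{th:2}, negligible terms are $o(\mathsf D)$. The restriction $|x|\le K_3N$ gives the tightness of $(R_\Gamma^2-R^2)/N$. All allowed translates of a class have asymptotically the same weight, which gives (i) and its independence from the shape. Finally, Proposition~\ref{prop:loop}(ii) holds for every choice of circuit, in particular for the choices maximising and minimising $F(\mathbf S(\Gamma))$. Inserting $F$ in the computation above thus multiplies the result by $\E[F(\mathbf S_\infty)]$, which gives (ii) and (iii).
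\end{proof}

\begin{proof}[Proof of Corollary~\textup{\ref{cor:window}}]
The function $v\mapsto v^2/(2\chi N^2)-2|W|R-\chi N^2/(2R^2)$ vanishes at $v_c$. Its derivative there is $2/R_c$, and its second derivative is $O(N^{-2})$. Using $|W|R_c^3=2\chi N^2$ and $v_c=3\chi N^2/R_c$, we get, for $v-v_c=o(N)$,
\[
\frac{\mathsf D}{\mathsf G}\sim\frac{\kappa N^2}{2\sqrt3\,\pi R_c}\exp\Big(\frac{2(v-v_c)}{R_c}-\frac{13\chi_3|W|}{6\chi}\Big).
\]
For the stated $v$, this tends to $\e^x$.
\end{proof}

\appendix
\section{Estimates on subcritical clusters}

\begin{proof}[Proof of Lemma~\textup{\ref{lem:clear}}]
Dominate the radii by an i.i.d.\ field on $\Z^2$ with distribution function $\exp(-C\e^{-ck})$. We test the given vertices one after the other. To test $z$, go through $\Z^2$ in a fixed order, skipping the radii already revealed, and ask whether $\rho_x\le\eta|x-z|$. At the first negative answer, stop, reveal $\rho_x$, and discard the given vertices within distance $\rho_x/\eta$ of $x$. There are at most $C\rho_x$ of these, since their differences lie in $Y\cup-Y$. If there is no negative answer, $z$ is clear.

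The unrevealed radii remain independent, and are only conditioned to be small. So each test succeeds with conditional probability at least $c$, and the number of vertices it uses up has a uniform exponential tail. Except with probability $C\e^{-cn}$, there are $cn$ tests and a positive proportion of them succeed.
\end{proof}

\begin{proof}[Proof of Proposition~\textup{\ref{prop:renewal}}]
Say that a cone is \emph{good} if, for all $x$, the probability that $x\in\cC_0$ and that $\hat\cC_0$ has no separating point is at most $C\e^{-t\cdot x-c|x|}$. Bounds of this form persist when $t$ moves slightly, which gives the local uniformity. Let $e$ be the lattice vector in the definition of admissibility of $Y$.

\emph{Step 1: there is a good cone.} Choose $Y_0$ inside $\{t\cdot y>0\}\cup\{0\}$, with $e$ in its interior and $Y_t\Subset Y_0$. If the direction of $x$ is not close to $n(t)$, then $\tau(x)\ge t\cdot x+c|x|$ and there is nothing to prove. Otherwise, (F4) and Lemma~\ref{lem:clear} give $c|x|$ $Y_0$-points of $\hat\cC_0$, up to the allowed error. Their scalar products with $t$ are spaced by at least $c$. If none of these products lies in $(0,t\cdot x)$, then some $y\in\cC_0$ has $t\cdot y\ge t\cdot x+c|x|$ or $t\cdot(x-y)\ge t\cdot x+c|x|$. By (F4), this has probability at most $C\e^{-t\cdot x-c|x|}$. So $Y_0$ is good.

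\emph{Step 2: a good admissible cone satisfies \textup{(b)}.} Cut $\hat\cC_0$ at all its separating points. This gives a first part, a chain of irreducible pieces and a last part. They can be chosen freely, and their weights multiply. Each is itself a decorated cluster without separating point, so under the weights tilted by $\e^{t\cdot X}$ its displacement has exponential tails. By (F2) and Lemma~\ref{lem:product}, so has the diameter of its body. With $G(t'):=\sum_{\gamma\text{ irreducible}}\bar w(\gamma)\e^{t'\cdot X(\gamma)}$, we get, for $t'$ near $t$,
\[
\sum_x\phi[0\leftrightarrow x]\,\e^{t'\cdot x}\asymp\sum_{n\ge0}G(t')^n .
\]
The left side is finite in the interior of $W$ and infinite outside $W$. So $G=1$ on $\partial W$ near $t$. The mean $\nabla G(t)$ is nonzero, because $X$ lies in a cone, and it is directed along $n(t)$.

\emph{Step 3: narrowing the cone.} Let $Y_1\subset Y_2$ be admissible, with $Y_2$ good, and define $\pi^\pm$ as in (c). The mean displacement lies in the interior of $Y_1$. Starting the chain with many single edges in a lattice direction interior to $Y_1$ shows that $\pi^\pm>0$. Let $u_n$ be the probability that $n$ independent pieces of law $\mathsf p_t^{Y_2}$ form a $Y_1$-piece. Up to probability $C\e^{-cn}$, the forward condition is decided by the first half of the chain and the backward one by the second half. So $u_n=\pi^+\pi^-+O(\e^{-cn})$.

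By unique factorisation, $(u_n)$ is the renewal sequence associated with the number of $Y_2$-pieces in an irreducible $Y_1$-piece, under the weights $\mathsf p_t^{Y_1}$. Kendall's theorem~\cite[Theorem 15.1.1]{MT} states that an aperiodic renewal sequence converges geometrically fast to a positive limit only if its step law has exponential tails. Hence $\mathsf p_t^{Y_1}$ is a probability measure, and this number has exponential tails and mean $1/(\pi^+\pi^-)$. Now condition the chain of $n$ pieces to be a $Y_1$-piece, and apply the law of large numbers to its displacement in both descriptions. This gives $\mathsf p_t^{Y_2}[X]=\pi^+\pi^-\,\mathsf p_t^{Y_1}[X]$.

We claim that, except with probability $C\e^{-cn}$, an unconditioned chain of $n$ pieces has $cn$ $Y_1$-points among its junctions of index in $[2n/5,3n/5]$. We may assume that $\sum|X_i|\le Cn$. Add $Kn$ independent pieces on each side. If $K$ is large, the long chain is a $Y_1$-piece with conditional probability at least $c$. But by the exponential tails just obtained, the probability that it is a $Y_1$-piece with too few $Y_1$-points in the given range is at most $C\e^{-cn}$. This proves the claim.

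\emph{Step 4: conclusion.} Take $Y_2=Y_0$ and an admissible $Y_1\Subset Y\cap Y_0$, and decompose $\hat\cC_0$ with respect to $Y_0$ as in Step 2. Fix a small $\eta>0$. Up to tilted weight $C\e^{-c|x|}$, the first and last parts have diameter at most $\eta|x|$, the chain has $n\ge c|x|$ pieces, its partial sums are within $\eta n$ of their means, and the claim above holds. The $Y_1$-points so obtained are separating $Y$-points of $\hat\cC_0$, at distance at least $|x|/4$ from $\{0,x\}$. This is (a). In particular every admissible cone is good, so Steps 2 and 3 give (b) and (c).
\end{proof}

\begin{proof}[Proof of Lemma~\textup{\ref{lem:tube}}]
We use a tree skeleton, as in~\cite{CIV}. Fix a large $k$ and set $x_0=0$. Let $O_n$ be the union of the $\tau$-balls of radius $k+\sqrt k$ around $x_0,\dots,x_n$. If possible, choose $x_{n+1}\in\cC_0\setminus O_n$, adjacent to one of these balls, and joined to $\tau$-distance $k$ by an open path avoiding $O_n$. We take this ball of smallest possible index, and join $x_{n+1}$ to its centre by a segment. The final tree is within Hausdorff distance $Ck$ of $\cC_0$.

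The indices of the parents are nondecreasing, so there are at most $(Ck)^n$ possible sequences of $n$ steps. Given the sequence, the $n$ connection events depend on regions at mutual distance at least $c\sqrt k$. By (F3) and (F4), the probability of making $n$ steps is at most $(Ck^2\e^{-k})^n$. Each step adds a $\tau$-length at most $k+2\sqrt k$. Hence, if $l<l'$ and $k$ is large, the tree has $\tau$-length at least $l'R$ with probability at most $\e^{-lR}$.

It remains to prove a deterministic statement. Consider clusters $\cC$ in $E_R$, with $R\to\infty$, within distance $o(R)$ of trees of $\tau$-length at most $(l+o(1))R$, where $l\le2|W|$. We claim that $l=2|W|$ and that $\cC/R$ approaches a translate of $\partial W$. Along a subsequence, $\cC/R$ converges to a compact connected set $S$. By Go\l ab's theorem~\cite{AT}, length is lower semicontinuous on such sets, so $S$ has $\tau$-length at most $l$. A point of the unbounded component of $\R^2\setminus S$ is eventually not enclosed by $\cC/R$. So the union $\Omega$ of the bounded components has area at least $|W|$. Its $\tau$-perimeter is at most $l$, since $\partial\Omega\subset S$. By Wulff's inequality~\cite{FM}, this perimeter is at least $2\sqrt{|W||\Omega|}$, with equality only for translated dilates of $W$, up to null sets. Therefore $l=2|W|$ and $S$ contains a translate of $\partial W$. Being connected and having no further length, $S$ is equal to it.
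\end{proof}

\end{document}
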